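\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cat}{\operatorname{cat}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\wcat}{\operatorname{wcat}}
\newcommand{\half}{[\tfrac12]}

\begin{document}

\title[L-S category of Lie groups at good primes]
{On the Lusternik-Schnirelmann category of $Spin(n)$ and the other
simple Lie groups at good primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a compact connected simple Lie group, localized at a set
  of primes, has L-S category equal to its rank if and only if all of
  these primes are good for the group.
  This determines the weak, ordinary and strong categories of $Spin(n)$
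  and $Sp(n)$ away from $2$ for every $n$.
  We also compute the categories of $G_2$, $F_4$ and $E_6$ at $3$, and
  those of two families of Stiefel manifolds away from $2$.
\end{abstract}

\maketitle

\section{Introduction}

All spaces are taken to be homotopy equivalent to CW-complexes.
For a map $f : X \to Z$ we write $\cat f \leq m$ if $X$ can be covered
by $m+1$ open sets on each of which $f$ is null-homotopic.
The Lusternik-Schnirelmann category $\cat X$ is the category of the
identity map.
We use Whitehead's criterion: $\cat f \leq m$ exactly when
$(f,\dots,f) : X \to Z^{m+1}$ can be deformed into the fat wedge
$T^{m+1}(Z)$.

There are two companion invariants.
We write $\wcat X \leq m$ if the reduced diagonal
$X \to \wedge^{m+1} X$ is null-homotopic, and $\Cat X \leq m$ if the
homotopy type of $X$ can be reached from a point by attaching $m$ cones
in succession.
The cup-length of $X$ in any multiplicative cohomology theory is at most
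$\wcat X$, and
\begin{equation*}
  \wcat X \leq \cat X \leq \Cat X .
\end{equation*}
Our general reference for these facts is \cite{clot}.

The first problem on Ganea's list \cite{ganea} asks for the category of
Lie groups and Stiefel manifolds.
Singhof \cite{singhof} proved that $\cat SU(n) = n-1$.
Among the other simply connected simple groups, values have been
published only in low rank:
$\cat Sp(2) = 3$ \cite{schweitzer}, $\cat Sp(3) = 5$ \cite{fgst,im},
$\cat G_2 = 4$ \cite{im}, $\cat Spin(7) = 5$ and $\cat Spin(8) = 6$ by
Iwase, Mimura and Nishimoto \cite{imn}, and $\cat Spin(9) = 8$ \cite{ik}.
For groups which are not simply connected see \cite{imn2}.
In arbitrary rank one has
$n+2 \leq \cat Sp(n) \leq \binom{n+1}{2}$ for $n \geq 3$ \cite{im,mp},
and a linear upper bound is conjectured in \cite{mt}.

We study the problem in all ranks after localization.
For a set of primes $P$, let $\lambda : X \to X_P$ be the localization.
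We write $X_{(p)}$ if $P = \{p\}$, and $X\half$ if $P$ is the set of odd
primes.
Let $G$ be a compact connected simple Lie group.
We call a prime \emph{bad} for $G$ if it divides a coefficient of the
highest root or the order of $\pi_1(G)$, and \emph{good} otherwise.
For the simply connected groups the bad primes are as follows:
\begin{equation*}
  \begin{array}{c|c|c|c}
    SU(n) & Sp(n)\ (n \geq 2),\ Spin(n)\ (n \geq 7)
    & G_2,\ F_4,\ E_6,\ E_7 & E_8 \\ \hline
    \text{none} & 2 & 2,\ 3 & 2,\ 3,\ 5
  \end{array}
\end{equation*}
If $p$ exceeds the Coxeter number, then $G_{(p)}$ is a product of odd
spheres \cite{serre,kumpel}, and so its category is the rank of $G$.
This condition excludes more and more primes as the rank grows.
Our main result gives the exact condition.

\begin{thm}
  \label{thm:main}
  Let $G$ be a compact connected simple Lie group of rank $\ell$.
  If every prime in $P$ is good for $G$, then
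  \begin{equation*}
    \wcat G_P = \cat G_P = \Cat G_P = \ell .
  \end{equation*}
  If $P$ contains a bad prime, then $\cat G_P > \ell$.
\end{thm}

Together with $Spin(4) \cong S^3 \times S^3$, this gives the following.

\begin{cor}
  The invariants $\wcat$, $\cat$ and $\Cat$ are all equal to
  $\lfloor n/2 \rfloor$ for $Spin(n)\half \simeq SO(n)\half$, $n \geq 3$,
  and to $n$ for $Sp(n)\half$, $n \geq 1$.
\end{cor}

We also obtain exact values at the bad prime $3$.

\begin{thm}
  \label{thm:three}
  $\cat (G_2)_{(3)} = 3$, $\cat (F_4)_{(3)} = 8$ and
  $\cat (E_6)_{(3)} = 10$.
\end{thm}

Thus $\cat G_{(p)}$ is determined for every simply connected simple $G$
and every odd prime $p$, except for the three pairs $(E_7,3)$, $(E_8,3)$
and $(E_8,5)$.

The method applies to Stiefel manifolds too.
Their integral category was found by Nishimoto \cite{nishimoto} in the
range $m \geq k$.

\begin{thm}
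  \label{thm:stiefel}
  Let $k \geq 1$.
  \begin{enumerate}
  \item For every $m \geq 0$, the category of $(Sp(m+k)/Sp(m))\half$ is $k$.
  \item For every odd $m \geq 3$, the category of $(SO(m+k)/SO(m))\half$
    is $\lceil k/2 \rceil$.
  \end{enumerate}
\end{thm}

These results fall short of the integral problem.
We do not determine the category of $Spin(n)$ or $Sp(n)$ at the prime
$2$, which by Theorem \ref{thm:main} is the only prime at which it can
exceed the rank.

In Section 2 we recall the covering of $G$ used by Hunziker and Sepanski
\cite{hs}.
They reduced the estimation of $\cat G$ to the relative categories of
$\ell+1$ conjugacy classes, and we show that all of these vanish at good
primes.
Section 3 turns the covering into a cone-decomposition of $G_P$.
Section 4 treats the bad primes and completes the proof of Theorem
\ref{thm:main}.
The other two theorems are proved in Section 5.

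\section{The covering of $G$ by neighbourhoods of conjugacy classes}

In this section and the next, $G$ is simple and simply connected of rank
$\ell$.
Let $\mathfrak t$ be the Lie algebra of a maximal torus.
We normalize the roots so that $\exp \xi$ acts on the root space of
$\alpha$ by $e^{2\pi \sqrt{-1}\,\alpha(\xi)}$.
Let $\alpha_1, \dots, \alpha_\ell$ be the simple roots and
$\tilde\alpha = \sum m_i \alpha_i$ the highest root, and put $m_0 = 1$.
The alcove
\begin{equation*}
  \Delta = \{ \xi \in \mathfrak t \mid \alpha_1(\xi) \geq 0, \dots,
  \alpha_\ell(\xi) \geq 0, \ \tilde\alpha(\xi) \leq 1 \}
\end{equation*}
is a simplex.
Its vertices are $v_0 = 0$ and $v_1, \dots, v_\ell$, where
$\alpha_j(v_i) = \delta_{ij}/m_i$.

We need two standard facts about simply connected compact groups.
First, every $x \in G$ is conjugate to $\exp q(x)$ for a unique
$q(x) \in \Delta$, and $q : G \to \Delta$ is continuous.
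Second, the centralizer $Z(\xi)$ of $\exp\xi$ is connected, and its roots
are the roots $\alpha$ with $\alpha(\xi) \in \mathbb Z$.

Let $\Delta_i \subset \Delta$ be the complement of the face opposite to
$v_i$, and put
\begin{equation*}
  U_i = q^{-1}(\Delta_i), \qquad O_i = q^{-1}(v_i).
\end{equation*}
The sets $U_i$ are open, and
\begin{equation}
  \label{eq:cover}
  U_0 \cup U_1 \cup \dots \cup U_\ell = G, \qquad
  U_1 \cup \dots \cup U_\ell = G \setminus \{1\}.
\end{equation}
The conjugacy class $O_i$ is a closed manifold of dimension at most
$\dim G - \ell$.
The following lemma is in \cite{hs}; we include the short proof.

\begin{lem}
  \label{lem:retract}
  $O_i$ is a deformation retract of $U_i$.
\end{lem}
\begin{proof}
  Let $\xi \in \Delta_i$ and put $\xi_t = (1-t)\xi + t v_i$.
  A positive root takes values in $[0,1]$ on $\Delta$.
  So if it is integral at $\xi$, it is constant on the smallest face
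  containing $\xi$, and this face contains $v_i$.
  Hence $Z(\xi) \subset Z(\xi_t)$ for $0 \leq t \leq 1$, and
  \begin{equation*}
    h_t\bigl(g (\exp \xi) g^{-1}\bigr) = g (\exp \xi_t) g^{-1}
  \end{equation*}
  is well defined.
  It is continuous because
  $G \times \Delta_i \times [0,1] \to U_i \times [0,1]$ is a proper
  surjection.
\end{proof}

For a connected compact Lie group $H$, let $\psi^k : H \to H$ be the
power map $x \mapsto x^k$.
Harris \cite{harris} used the invertibility of $\psi^2$ away from $2$ to
split certain fibrations over symmetric spaces.
We use the same principle in the following form.

\begin{lem}
  \label{lem:power}
  Suppose that no prime in $P$ divides $k$.
  If $f : Y \to H$ is a map such that $f(y)^k$ does not depend on $y$,
  then $\lambda f : Y \to H_P$ is null-homotopic.
\end{lem}
\begin{proof}
  The map $\psi^k$ induces multiplication by $k$ on $\pi_*(H)$, so its
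  localization $\psi^k_P$ is a homotopy equivalence.
  The composite $\psi^k_P \lambda f$ is homotopic to the constant map
  $\lambda \psi^k f$.
\end{proof}

\begin{prop}
  \label{prop:null}
  If no prime in $P$ divides $m_i$, then $\lambda : G \to G_P$ is
  null-homotopic on $O_i$, and hence on $U_i$.
\end{prop}
\begin{proof}
  Every root is integral at $m_i v_i$, so $\exp(m_i v_i)$ is central.
  Therefore
  \begin{equation*}
    \bigl(g (\exp v_i) g^{-1}\bigr)^{m_i} = \exp(m_i v_i)
  \end{equation*}
  for all $g \in G$.
  Now apply Lemma \ref{lem:power} to the inclusion of $O_i$, and then
  Lemma \ref{lem:retract}.
\end{proof}

\begin{rem}
  There is also an integral statement: if every $m_i$ divides $k > 0$,
  then $\cat \psi^k = \ell$.
  Indeed, $\psi^k$ is constant on each $O_i$, and it is an isomorphism on
  $H^*(G;\mathbb Q)$, which is an exterior algebra on $\ell$ generators.
  For example, the squaring maps of $Spin(n)$, $n \geq 5$, and of $Sp(n)$
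  have categories $\lfloor n/2 \rfloor$ and $n$.
\end{rem}

\section{The cone-decomposition of $G_P$}

The next lemma lets us pass from the map $\lambda$ to the localized
space.

\begin{lem}
  \label{lem:local}
  Let $Z$ be simply connected and $P$-local, and let $f : X \to Z$ be a
  map.
  If $i : A \to X$ induces an isomorphism on $H_*(-;\mathbb Z_P)$, then
  $\cat f = \cat (f i)$.
  In particular $\cat X_P = \cat(\lambda : X \to X_P) \leq \cat X$ for
  simply connected $X$.
\end{lem}
\begin{proof}
  Clearly $\cat(fi) \leq \cat f$.
  Suppose that $\cat(fi) \leq m$.
  The spaces $T^{m+1}(Z)$ and $Z^{m+1}$ are simply connected with
  $P$-local reduced homology, so they are $P$-local.
  By obstruction theory, $i$ induces a bijection on homotopy classes of
  maps into either of them.
  Hence a compression of $(fi,\dots,fi)$ into $T^{m+1}(Z)$ extends up to
  homotopy over $X$, and the extension is homotopic to $(f,\dots,f)$ in
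  $Z^{m+1}$.
\end{proof}

Proposition \ref{prop:null} and Lemma \ref{lem:local} already give
$\cat G_P \leq \ell$ at good primes.
To reach $\Cat$, we use the following theorem of Takens \cite{takens}
(see also \cite[Chapter 3]{clot}):
if $\cat X \leq m$ with $m \geq 1$, then $\Cat(X \vee \Sigma W) \leq m$
for some space $W$.

\begin{thm}
  \label{thm:cone}
  If every prime in $P$ is good for $G$, then $\Cat G_P \leq \ell$.
\end{thm}
\begin{proof}
  If $\ell = 1$ then $G = S^3$, so assume that $\ell \geq 2$.
  Put $d = \dim G$ and $A = G \setminus \{1\}$.
  Then $A$ is simply connected and $G \simeq A \cup e^d$, so
  \begin{equation}
    \label{eq:top}
    G_P \simeq A_P \cup C S^{d-1}_P .
  \end{equation}

  Let $1 \leq i \leq \ell$.
  The map $O_i \to A_P$ becomes null-homotopic in $G_P$ by Proposition
  \ref{prop:null}.
  The pair $(G_P, A_P)$ is $(d-1)$-connected and $\dim O_i \leq d-2$, so
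  the null-homotopy can be compressed into $A_P$.
  By Lemma \ref{lem:retract}, $\lambda : A \to A_P$ is null-homotopic on
  each of $U_1, \dots, U_\ell$.
  It follows from (\ref{eq:cover}) and Lemma \ref{lem:local} that
  $\cat A_P \leq \ell - 1$.

  Choose $W$ with $\Cat(A_P \vee \Sigma W) \leq \ell-1$.
  We attach one more cone, using the attaching map in (\ref{eq:top})
  together with the identity of $\Sigma W$:
  \begin{equation*}
    G_P \simeq (A_P \vee \Sigma W) \cup C(S^{d-1}_P \vee \Sigma W).
  \end{equation*}
  This is a cone-decomposition of length at most $\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We need three lower bounds.
The first covers the primes at which $G$ has torsion.

\begin{lem}
  \label{lem:torsion}
  Let $G$ be a compact connected Lie group of rank $\ell$.
  If $H^*(G;\mathbb Z)$ has $p$-torsion, then the mod $p$ cup-length of
  $G$ exceeds $\ell$.
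\end{lem}
\begin{proof}
  By Borel's structure theorem for Hopf algebras, $H^*(G;\mathbb F_p)$ is
  a tensor product of algebras $\mathbb F_p[x_i]/(x_i^{h_i})$.
  Its cup-length is $c = \sum (h_i - 1)$, and its dimension is
  $\prod h_i \leq 2^c$.
  Because of the torsion, this dimension exceeds
  $\dim H^*(G;\mathbb Q) = 2^\ell$.
\end{proof}

The second is a $2$-local form of a bound of Iwase and Mimura \cite{im},
and we follow their idea of using generalized cohomology.

\begin{lem}
  \label{lem:sp}
  $\cat Sp(n)_{(2)} \geq n+1$ for $n \geq 2$.
\end{lem}
\begin{proof}
  We use connective real $K$-theory $ko$, which is symplectically
  oriented.
  Let $p_i \in ko^{4i}(BSp(n))$ be the Pontryagin classes.
  For a closed connected oriented manifold $M$, let
  $\tau_M \in ko^{\dim M}(M)$ be the class given by the collapse onto the
  top cell.

  The suspension $x \in \widetilde{ko}{}^3(Sp(n))$ of $p_1$ restricts to
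  a generator on $S^3$.
  The threefold reduced diagonal of $Sp(2)$ is the composite
  \begin{equation*}
    Sp(2) \longrightarrow S^{10} \overset{\eta}{\longrightarrow} S^9
    \subset \wedge^3 Sp(2)
  \end{equation*}
  (see \cite{schweitzer,im}).
  Hence $x^3$ restricts to $\eta\,\tau_{Sp(2)}$ on $Sp(2)$.

  Let $\pi : Sp(n) \to M = Sp(n)/Sp(2)$ be the projection.
  For $3 \leq i \leq n$ the class $p_i$ vanishes on $BSp(2)$.
  Through $\Sigma M \to BSp(n)/BSp(2)$ it therefore gives a class
  $y_i \in \widetilde{ko}{}^{4i-1}(M)$.
  These classes reduce to the exterior generators of $H^*(M;\mathbb Z)$.
  Since $ko^{\dim M}(M) \cong H^{\dim M}(M;\mathbb Z)$, their product is
  $\pm\tau_M$.
  Now $\pi^*\tau_M$ is the Thom class of a fibre of $\pi$, so
  \begin{equation*}
    x^3 \, \pi^*(y_3 \cdots y_n) = \eta\, \tau_{Sp(n)} .
  \end{equation*}
  The top cell of the parallelizable manifold $Sp(n)$ splits off stably,
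  so this class has order exactly $2$.
  Thus $Sp(n)_{(2)}$ has a non-zero product of $n+1$ reduced classes in
  $ko_{(2)}$-cohomology.
\end{proof}

The third uses a Steenrod operation on a Ganea space, in the manner of
the module category weight of Iwase and Kono \cite{ik}.

\begin{lem}
  \label{lem:g2}
  $\cat (G_2)_{(3)} = 3$.
\end{lem}
\begin{proof}
  We localize all spaces at $3$ and take homology with coefficients in
  $\mathbb F_3$.
  Put $X = (G_2)_{(3)}$.
  Then $H^*(X) = \Lambda(x_3, x_{11})$ and
  $X \simeq S^3 \cup_\alpha e^{11} \cup e^{14}$, so $\cat X \leq 3$.
  Since $\pi_{10}(G_2) = 0$ \cite{mimura}, the element $\alpha$ generates
  $\pi_{10}(S^3) \cong \mathbb Z/3$.

  First we compute the Hopf invariant of $\alpha$ in Toda's fibration
  \cite{toda}
  \begin{equation*}
    J_2(S^2) \longrightarrow \Omega S^3 \overset{H}{\longrightarrow}
    \Omega S^7 .
  \end{equation*}
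  Here $J_2(S^2) \simeq \mathbb CP^2$, so
  $\pi_5(J_2(S^2)) \cong \mathbb Z_{(3)}$.
  As $\pi_5(\Omega S^3) \cong \mathbb Z/3$, the boundary map sends the
  bottom class of $\Omega S^7$ to three times a generator.
  It therefore kills the generator $\alpha_1$ of
  $\pi_9(\Omega S^7) \cong \mathbb Z/3$.
  So $H$ is onto on $\pi_9$, and the adjoint $\tilde\alpha$ of $\alpha$
  satisfies $H(\tilde\alpha) = \pm\alpha_1$.

  Through degree $10$, the homology of $\Omega X$ is that of
  $\Omega S^3 \cup_{\tilde\alpha} e^{10}$.
  It has a basis consisting of the powers of $z \in H_2(\Omega S^3)$ and
  a class $y$ of degree $10$.
  Let $\mathcal P$ be the dual of the Steenrod operation $\mathcal P^1$.
  We have $\mathcal P z^j = 0$, since $\Sigma\Omega S^3$ is a wedge of
  spheres.
  The map $H$ extends to a map
  \begin{equation*}
    \Omega S^3 \cup_{\tilde\alpha} e^{10} \longrightarrow
    \Omega S^7 \cup_{\pm\alpha_1} e^{10},
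  \end{equation*}
  and $\mathcal P^1$ detects $\alpha_1$.
  Hence $\mathcal P y \neq 0$, and we may assume that $\mathcal P y = z^3$.

  Suppose that $\cat X \leq 2$.
  Then the canonical map from the projective plane $P^2(\Omega X)$ to $X$
  has a homotopy section $s$.
  Let
  \begin{equation*}
    \rho : P^2(\Omega X) \longrightarrow P^2(\Omega X)/\Sigma\Omega X
    \simeq \Sigma\Omega X \wedge \Sigma\Omega X
  \end{equation*}
  be the collapse, and let $\mu$ generate $H_{14}(X)$.
  Omitting suspensions, we can write
  \begin{equation*}
    \rho_* s_* \mu = a\, z \otimes y + b\, y \otimes z
    + \sum_{j=1}^{5} c_j\, z^j \otimes z^{6-j}.
  \end{equation*}
  The pull-back of $x_3 x_{11}$ to $P^2(\Omega X)$ is
  $\pm\rho^*(\sigma x_3 \otimes \sigma x_{11})$, where $\sigma$ is the
  cohomology suspension.
  The class $\sigma x_{11}$ vanishes on the decomposable element $z^5$,
  while $\langle x_3 x_{11}, \mu \rangle \neq 0$.
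  So $a \neq 0$, and
  \begin{equation*}
    \rho_* s_* \mathcal P \mu = a\, z \otimes z^3 + b\, z^3 \otimes z
    \neq 0 .
  \end{equation*}
  This is impossible, because $\mathcal P\mu \in H_{10}(X) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Suppose that every prime in $P$ is good.
  Then the universal covering of $G$ is a $P$-equivalence, and Theorem
  \ref{thm:cone} gives $\Cat G_P \leq \ell$.
  The rational cup-length gives $\wcat G_P \geq \ell$.

  Now let $p \in P$ be bad.
  If $H^*(G;\mathbb Z)$ has $p$-torsion, then $\cat G_P > \ell$ by Lemma
  \ref{lem:torsion}.
  The same lemma applies if any prime in $P$ divides the order of
  $\pi_1(G)$.
  So we may assume that $G$ is simply connected and has no $p$-torsion.
  By Borel \cite{borel}, the torsion primes are $2$ for $Spin(n)$,
  $n \geq 7$, and for $G_2$; $2$ and $3$ for $F_4$, $E_6$ and $E_7$; and
  $2$, $3$ and $5$ for $E_8$.
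  Comparing with the table in Section 1, we are left with
  $(G,p) = (Sp(n),2)$, $n \geq 2$, and $(G,p) = (G_2,3)$.
  Since $\cat G_P \geq \cat G_{(p)}$ by Lemma \ref{lem:local}, these cases
  follow from Lemmas \ref{lem:sp} and \ref{lem:g2}.
\end{proof}

\section{Proofs of Theorems \ref{thm:three} and \ref{thm:stiefel}}

For $F_4$ and $E_6$ we use the $3$-local decompositions
\begin{equation}
  \label{eq:split}
  (F_4)_{(3)} \simeq K \times B, \qquad
  (E_6)_{(3)} \simeq (F_4)_{(3)} \times (E_6/F_4)_{(3)},
\end{equation}
due to Harper \cite{harper} and Harris \cite{harris,harris2}
respectively.
The mod $3$ cohomology rings of the factors are
\begin{gather*}
  H^*(K) = \Lambda(x_3,x_7) \otimes \mathbb F_3[x_8]/(x_8^3), \qquad
  x_7 = \mathcal P^1 x_3, \quad x_8 = \beta x_7, \\
  H^*(B) = \Lambda(x_{11},x_{15}), \qquad
  H^*(E_6/F_4) = \Lambda(x_9,x_{17}).
\end{gather*}
The next proof is an instance of the superadditivity of categorical
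sequences \cite{nss}.

\begin{lem}
  \label{lem:harper}
  $\cat K \leq 6$.
\end{lem}
\begin{proof}
  Choose a finite simply connected complex $K'$ of dimension $26$ with
  localization $\lambda : K' \to K$.
  The map $\lambda$ is null-homotopic on the $2$-skeleton.
  On the $7$-skeleton it factors up to homotopy through
  $(S^3 \cup_{\alpha_1} e^7)_{(3)}$.
  This space is a retract of $(\Sigma \mathbb CP^3)_{(3)}$, so $\lambda$
  has category at most $1$ on the $7$-skeleton.

  Let $(\delta_1,\dots,\delta_4) : K' \to (K')^4$ be a cellular
  approximation of the diagonal.
  Since $8+8+8+3 > 26$, every point of $K'$ is sent either into the
  $7$-skeleton by one of $\delta_1, \delta_2, \delta_3$, or into the
  $2$-skeleton by $\delta_4$.
  Each $\delta_i$ is homotopic to the identity.
  Taking preimages of neighbourhoods which retract by deformation onto
  the skeleta, we cover $K'$ by $2+2+2+1 = 7$ open sets on which
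  $\lambda$ is null-homotopic.
  The result follows from Lemma \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
  The case of $G_2$ is Lemma \ref{lem:g2}.
  The spaces $B$ and $(E_6/F_4)_{(3)}$ are localizations of $8$-connected
  complexes of dimension $26$, so each has category at most $2$.
  By (\ref{eq:split}), Lemma \ref{lem:harper} and the product inequality,
  we have $\cat (F_4)_{(3)} \leq 8$ and $\cat (E_6)_{(3)} \leq 10$.

  For the lower bounds we use category weight \cite{fh,rudyak}.
  Weights are superadditive under products, and the weight of a non-zero
  class is at most the category.
  We have $\sigma x_8 = \pm\beta((\sigma x_3)^3) = 0$, so $x_8$ has weight
  at least $2$.
  The non-zero classes $x_3x_7x_{11}x_{15}x_8^2$ for $F_4$ and
  $x_3x_7x_9x_{11}x_{15}x_{17}x_8^2$ for $E_6$ therefore have weights at
  least $8$ and $10$.
\end{proof}

For Stiefel manifolds we replace the alcove by Miller's filtration
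\cite{miller}.
Let $\mathbb K$ be $\mathbb R$ or $\mathbb H$, and let $V$ be the manifold
of linear isometries $\mathbb K^k \to \mathbb K^k \oplus \mathbb K^m$.
Let $F_j \subset V$ consist of the isometries which differ from the
inclusion by a map of rank at most $j$.
These are subpolyhedra
\begin{equation*}
  * = F_0 \subset F_1 \subset \dots \subset F_k = V .
\end{equation*}
Miller shows that $F_j \setminus F_{j-1}$ is the total space of the vector
bundle $\mathrm{ad}(\gamma) \oplus \mathrm{Hom}(\gamma, \mathbb K^m)$ over
the Grassmannian $Gr_j(\mathbb K^k)$, and that $F_j/F_{j-1}$ is its Thom
space.
Here $\gamma$ is the tautological bundle and $\mathrm{ad}(\gamma)$ is its
bundle of skew-adjoint endomorphisms.
The zero section sends a subspace $L$ to the involution $r_L$ of
$\mathbb K^k$ which is $-1$ on $L$ and $1$ on $L^\perp$.

\begin{proof}[Proof of Theorem \ref{thm:stiefel}]
  The rational cohomology of $V$ is an exterior algebra on $k$ generators
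  in case (1), and on $\lceil k/2 \rceil$ generators in case (2).
  This gives the lower bounds.

  Let $c_j$ be the category of the restriction of
  $\lambda : V \to V\half$ to $F_j$.
  Then $c_0 = 0$, and $c_k = \cat V\half$ by Lemma \ref{lem:local}.
  The zero section lifts to $Sp(m+k)$ by $L \mapsto r_L \oplus 1$, and to
  $SO(m+k)$ by
  \begin{equation*}
    L \longmapsto r_L \oplus \mathrm{diag}((-1)^j, 1, \dots, 1).
  \end{equation*}
  The values of these lifts have square $1$.
  So $\lambda$ is null-homotopic on $F_j \setminus F_{j-1}$ by Lemma
  \ref{lem:power}, and hence
  \begin{equation}
    \label{eq:step}
    c_j \leq c_{j-1} + 1 .
  \end{equation}
  This proves (1).

  In case (2), suppose first that $k$ is even, and let $j$ be odd.
  The first Stiefel-Whitney class of Miller's bundle is
  $(j-1+m)\,w_1(\gamma) = w_1(\gamma)$.
  By the Thom isomorphism, $H_*(F_j, F_{j-1}; \mathbb Z\half)$ is, up to a
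  shift, the $(-1)$-eigenspace of orientation reversal on the homology of
  the Grassmannian of oriented $j$-planes.
  As $j$ is odd, orientation reversal is induced by $-1 \in SO(k)$, so it
  is homotopic to the identity.
  The eigenspace is therefore zero, and $c_j = c_{j-1}$ by Lemma
  \ref{lem:local}.
  Using (\ref{eq:step}) for even $j$, we get $c_k \leq k/2$.

  Finally let $k$ be odd, so that $n = m+k$ is even.
  Composing the reflection in $x^\perp$ with a fixed reflection defines a
  map $s : S^{n-1} \to SO(n)$ whose projection to $S^{n-1}$ has degree
  $\pm 2$.
  The map
  \begin{equation*}
    S^{n-1} \times SO(n-1)/SO(m) \longrightarrow SO(n)/SO(m), \qquad
    (x,v) \longmapsto s(x)v,
  \end{equation*}
  covers this map of degree $\pm2$ and is a homeomorphism on each fibre.
  Hence it is an equivalence away from $2$.
  The product inequality and the even case give
  $\cat V\half \leq 1 + (k-1)/2 = \lceil k/2 \rceil$.
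\end{proof}

\end{document}
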